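\documentclass[a4paper,10pt]{article}
\usepackage[OT2,T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=2.3cm]{geometry}
\DeclareSymbolFont{cyr}{OT2}{wncyr}{m}{n}
\DeclareMathSymbol{\Sha}{\mathalpha}{cyr}{"58}
\newcommand{\Z}{\mathbf Z}\newcommand{\Q}{\mathbf Q}\newcommand{\R}{\mathbf R}
\newcommand{\F}{\mathbf F}\newcommand{\PP}{\mathbf P}
\newcommand{\A}{\mathscr A}\newcommand{\B}{\mathscr B}\newcommand{\Oc}{\mathscr O}
\newcommand{\T}{\mathscr T}\newcommand{\M}{\mathsf A}
\renewcommand{\H}{\mathrm H}
\newcommand{\av}[1]{\langle#1\rangle}\newcommand{\ol}{\overline}
\DeclareMathOperator{\rk}{rk}\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Alb}{Alb}\DeclareMathOperator{\mult}{mult}
\newtheorem{main}{Theorem}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
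\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title{On the conjecture of Birch and Swinnerton-Dyer for Abelian schemes with many moduli over finite fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Keller proved the prime-to-$p$ part of the conjecture of Birch and Swinnerton-Dyer for Abelian schemes over smooth projective varieties over finite fields, assuming that one primary component of the Tate-Shafarevich group is finite. We remove this assumption whenever no component of a Newton stratum of the base has exactly one modulus up to isogeny. We also prove the rank conjecture, over every finitely generated field of characteristic $p$, for principally polarised Abelian varieties of dimension $g\geq2$ whose moduli fill a subvariety of codimension less than $\lfloor g/2\rfloor$ in a Newton stratum, or a general complete intersection of codimension less than $\lfloor g^2/4\rfloor$ in it. There is no restriction on $p$ or on the rank.

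\medskip\noindent\textbf{Keywords:} Birch-Swinnerton-Dyer conjecture; Tate-Shafarevich groups; Newton polygons; heights

\noindent\textbf{MSC 2020:} 11G40, 11G10, 11G50, 14G17, 14K10
\end{abstract}

\tableofcontents

\section{Introduction}

For an Abelian variety over a global function field of characteristic $p$, the conjecture of Birch and Swinnerton-Dyer is equivalent to the finiteness of one primary component of the Tate-Shafarevich group. This was proved by Peter Schneider~\cite{Sch} away from $p$ and by Kazuya Kato and Fabien Trihan~\cite{KT} in general. The finiteness itself is open. James Milne~\cite{Mil} proved it for constant Abelian varieties. In this article we prove it for large classes of non-constant Abelian varieties over function fields of \emph{higher dimension}.

Let $X$ be a smooth projective geometrically connected variety over $k=\F_q$ and $\A/X$ an Abelian scheme. Timo Keller~\cite{Kel19} attached an $L$-function to $\A/X$. Its vanishing order $\rho(\A/X)$ at $s=1$ is the multiplicity of the Frobenius eigenvalue $1$ on $\H^1(\ol X,V_\ell\A)$. His main theorem~\cite[Theorem~1]{Kel19} says that $\rho(\A/X)\geq\rk\A(X)$, with equality iff the $\ell$-primary part of $\Sha(\A/X)=\H^1(X,\A)$ is finite for one $\ell\ne p$. In that case $\Sha(\A/X)[\text{non-}p]$ is finite, and the leading coefficient $L^*$ with respect to $1-q^{1-s}$ satisfies
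\begin{equation}\label{eq:BSD}
|L^*|_\ell^{-1}=\frac{|\Sha(\A/X)[\ell^\infty]|\cdot R_\ell(\A/X)}{|\A(X)[\ell^\infty]|\cdot|\H^2(\ol X,T_\ell\A)^{G_k}|}\qquad\text{for all }\ell\neq p,
\end{equation}
where $R_\ell$ is a cohomological regulator. In all cases where he verifies the hypothesis, the generic fibre becomes isogenous to a constant Abelian variety over a finite extension.

Veronika Ertl, Timo Keller and Yanshuai Qin treated an arbitrary Abelian variety $A$ over a finitely generated field $K$ of characteristic $p$. They let $\Sha(A/K)\subseteq\H^1(K,A)$ be the group of classes which die in the strict Henselisation at every discrete valuation. They prove~\cite[Theorem~A]{EKQ} that $\Sha(A/K)[\ell^\infty]$ is finite for one $\ell\neq p$ iff $\Sha(A/K)$ has finite exponent iff the \emph{rank conjecture} holds, i.\,e.\ iff $\rk A(K)$ is the order of the Hasse-Weil $L$-function of $A$ at $s=\operatorname{trdeg}K$.

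Our criterion for finiteness uses the following invariant. The \textbf{isogeny dimension} $\iota(A)$ is the least transcendence degree of an algebraically closed subfield $F\subseteq\ol K$ such that $A_{\ol K}$ is isogenous to an Abelian variety defined over $F$. Thus Keller's unconditional cases have $\iota=0$, and the open cases over global function fields have $\iota=1$.

In section~\ref{sec:T}, we collect properties of the Tate module of the group of $\A$-torsors. In section~\ref{sec:big}, we show that an element of it which vanishes along a nef and big divisor vanishes generically. In section~\ref{sec:Newton}, we find such divisors in the locus where the Newton polygon jumps, provided that $\iota\geq2$, and argue by induction. Section~\ref{sec:moduli} gives numerical conditions under which the induction never meets the value $\iota=1$. Section~\ref{sec:curve} deals with restriction to curves.

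We now state the results.

\begin{main}\label{main1}
Let $\A/X$ be an Abelian scheme over a smooth projective geometrically connected variety over $k$. Let $y_1,\dots,y_s$ be the generic points of those irreducible components of the Newton strata of $X$ for which $\iota(\A_{y_i})=1$. Then for every $\ell\neq p$ the map
\[
\Sha(\A/X)[\ell^\infty]\to\bigoplus_{i=1}^s\H^1(\kappa(y_i),\A)
\]
has finite kernel. In particular, if $s=0$, then $\rho(\A/X)=\rk\A(X)$, the group $\Sha(\A/X)[\text{non-}p]$ is finite, and~\eqref{eq:BSD} holds.
\end{main}

The next result allows bad reduction. Let $\M_g$ be the moduli scheme of principally polarised Abelian varieties of dimension $g$ in characteristic $p$, with a fixed full level $\geq3$ prime to $p$. Let $\M_g^*$ be its minimal compactification. Write $W_\nu\subseteq\M_g$ for the locus with Newton polygon $\nu$, and $\ol W_\nu$ for its closure in $\M_g^*$.

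\begin{main}\label{main2}
Let $K$ be any finitely generated field of characteristic $p$ and $A/K$ a principally polarised Abelian variety of dimension $g\geq2$ with Newton polygon $\nu$. Let $Z\subseteq\ol W_\nu$ be the closure of a moduli point of $A$. Assume that

\noindent(a) $Z$ has codimension less than $\lfloor g/2\rfloor$ in $\ol W_\nu$, or

\noindent(b) $Z$ is a component of the intersection of $\ol W_\nu$ with fewer than $\lfloor g^2/4\rfloor$ general hypersurfaces.

\noindent Then $\Sha(A/K)[\ell^\infty]$ is finite for all $\ell\neq p$, and the rank conjecture holds for $A/K$. If $A$ is the generic fibre of an Abelian scheme over a smooth projective variety, then~\eqref{eq:BSD} holds.
\end{main}

Condition (a) holds if $A$ has $p$-rank $f$ and more than $g(g-1)/2+f-\lfloor g/2\rfloor$ moduli. Examples are the Jacobians of the generic curves of genus $2$, $3$ and $4$, and all non-ordinary principally polarised Abelian surfaces with two moduli. In (b), $\lfloor(g+1)^2/4\rfloor+1$ moduli suffice in the ordinary case. The hypotheses depend only on $Z$, so they persist over every finitely generated extension of $K$, and arbitrarily large ranks occur. If $\nu$ has $p$-rank $0$, then $Z$ is a projective subvariety of $\M_g$, and we obtain~\eqref{eq:BSD} over every smooth projective $X$ mapping onto $Z$. These Abelian schemes have $\iota\geq2$ unless $\nu$ is supersingular.

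Keller reduces his conjecture over a surface $S$ to a curve $C\subset S$ if $\rk\A(C)=\rk\A(S)$, and he asks whether such a curve always exists~\cite[section~7]{Kel19}. As a by-product, we show that this condition is not needed and that it cannot always be met.

\begin{main}\label{main3}
(a) Let $\A/X$ be as in Theorem~\ref{main1}, and let $C\subseteq X$ be a one-dimensional intersection of $\dim X-1$ ample divisors, with normalisation $\tilde C$. Then
\[
\rho(\A/X)-\rk\A(X)\leq\rho(\A/\tilde C)-\rk\A(\tilde C).
\]
(b) There is a relative elliptic curve $\A$ over a smooth projective surface $S$ over a finite field such that $\rk\A(C)\neq\rk\A(S)$ for every smooth projective curve $C\to S$.
\end{main}

We do not prove the conjecture in general: the case $\iota=1$ remains open. Allowing codimension $g-1$ in Theorem~\ref{main2}\,(a) would already prove the conjecture for all elliptic curves over global function fields (Remark~\ref{rem:sharp}). In this sense our bound is optimal for $g=2$. For $g\geq3$ a gap remains.

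The earlier result closest to section~\ref{sec:big} is Matthew Morrow's theorem~\cite{Mor} that a line bundle on a smooth ample divisor lifts rationally to the ambient variety if its crystalline class does. We have to deal with $\Z_\ell$-linear combinations of algebraic classes. Christopher Lazda and Ambrus P\'al~\cite{LP} showed that the local form of Morrow's theorem fails for $\Q_p$-linear combinations, and our argument is global and of a different kind. Algebraisation along a positive subvariety goes back to~\cite{Har,Bos}. The use of Bogomolov's inequality to extend a pencil from a curve to a surface is an idea of Reider and Lazarsfeld, see~\cite{Laz}. The proof that the Hodge bundle is torsion in Lemma~\ref{lem:OZ} is a form of Raynaud's trick.

\paragraph{Notation.} All schemes have characteristic $p$, $k$ is a finite field, and $\ell\neq p$ is a prime. Cohomology is \'etale. We write $\kappa(y)$ for a residue field and $\A^t$ for a dual Abelian scheme, and we put $\dim\emptyset=-\infty$. The Hodge line bundle $\omega$ is ample on $\M_g^*$~\cite[V.2]{FC}. Over a normal Noetherian base, Abelian schemes are projective~\cite[XI.1.4]{Ray}, and homomorphisms between their generic fibres extend~\cite[I.2.7]{FC}. If $\A$ is projective, then $(\A\times\A^t)^4$ is principally polarised (Zarhin's trick, see~\cite{MB}). Alterations are those of~\cite{dJ}.

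\section{The Tate module of the group of torsors}\label{sec:T}

\subsection{Vanishing at a point}

\begin{definition}
For an Abelian scheme $\A/Y$ put $\T(Y)=T_\ell\H^1(Y,\A)$. An element $\xi=(\xi_n)_n\in\T(Y)$ \textbf{vanishes at} $y\in Y$ if its image in $\T(\kappa(y))$ is zero.
\end{definition}

A homomorphism induces an injection on Tate modules if the torsion of its kernel has finite exponent. This applies to isogenies and, by the trace, to pull-back along finite \'etale coverings.

If the class of a torsor $P$ is killed by an integer $N$ prime to $p$, there is a morphism
\begin{equation}\label{eq:psi}
\psi\colon P\to\A\quad\text{with}\quad\psi(x+a)=\psi(x)+Na.
\end{equation}
It is finite \'etale, so $P$ is a proper $Y$-scheme. If $\A(Y)$ is finitely generated, the Kummer sequence gives an exact sequence
\begin{equation}\label{eq:Kummer}
0\to\A(Y)\otimes\Z_\ell\to\H^1(Y,T_\ell\A)\to\T(Y)\to0.
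\end{equation}

\begin{lemma}\label{lem:basic}
(a) Pull-back along a finite universal homeomorphism of Noetherian schemes is injective on $\T$.

\noindent(b) For a finitely generated field extension $L/F$, the map $\T(F)\to\T(L)$ is injective.

\noindent(c) If $Y$ is of finite type over a field and $\xi\in\T(Y)$ vanishes at $y$, it vanishes at every specialisation of $y$.
\end{lemma}
\begin{proof}
(a) Some power $\mathrm{Fr}^e$ of the absolute Frobenius factors through the given morphism. The torsor $\mathrm{Fr}^{e*}P$ is the push-out of $P$ along the relative Frobenius, and its push-out along the Verschiebung has class $p^e[P]$. So $p^e$ kills the kernel on $\H^1$.

(b) For finite extensions use the trace and (a). A proper $F$-scheme with an $F(t)$-point has an $F$-point, which settles purely transcendental extensions.

(c) Let $y'\neq y$ be a specialisation. Choose a discrete valuation ring of $\kappa(y)$ centred at $y'$ whose residue field is finitely generated over $\kappa(y')$. Now apply the valuative criterion of properness and (b).
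\end{proof}

\begin{lemma}\label{lem:curve}
Let $C$ be a proper scheme of pure dimension $1$ over a finitely generated field $F$. If $\xi\in\T(C)$ vanishes at the generic points of $C$, then $\xi=0$.
\end{lemma}
\begin{proof}
We may extend $F$ finitely. So assume that the normalisation $\tilde C$ of $C_{\rm red}$ is smooth and that all its points above singular points of $C_{\rm red}$ are rational. Glue the points of $\tilde C$ having the same image in $C$. This gives $\sigma\colon\tilde C\to C'$ and a finite universal homeomorphism $C'\to C$. On $C'$ there is an exact sequence
\[
0\to\A\to\sigma_*\A\to\bigoplus_x\A_x^{r_x-1}\to0,
\]
where $r_x$ is the number of points above $x$. By the theorem of Mordell-Weil-Lang-N\'eron, the kernel of $\H^1(C',\A)\to\H^1(\tilde C,\A)$ is therefore finitely generated. Hence $\T(C)\to\T(C')\to\T(\tilde C)$ are injective. Finally, a generically trivial torsor on $\tilde C$ is trivial by properness.
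\end{proof}

\subsection{Constant Abelian schemes and Tate-Shafarevich groups}

The following is a standard consequence of the theorem of Tate, Zarhin and Mori~\cite{Tat,MB,Zar} that
\[
\Hom(B',B)\otimes\Z_\ell=\Hom_{G_F}(T_\ell B',T_\ell B)
\]
for Abelian varieties over a finitely generated field $F$ of characteristic $p$.

\begin{lemma}\label{lem:const}
Let $Y$ be a connected proper scheme over a finitely generated field $F$, and let $\A=B\times_FY$. If $\xi\in\T(Y)$ vanishes at one point, it vanishes at all points.
\end{lemma}
\begin{proof}
By connectedness and Lemma~\ref{lem:basic}\,(c), we may assume that $Y$ is integral and that $\xi$ vanishes at a closed point $y$, and it suffices to treat the generic point. After an alteration and a finite extension of $F$, the variety $Y$ is smooth, projective and geometrically connected, and $y$ is rational.

By~\eqref{eq:Kummer}, $\xi$ lifts to $\H^1(Y,T_\ell B)$. After subtracting an element of $B(F)\otimes\Z_\ell$, the lift is zero at $y$. By the Hochschild-Serre sequence, the classes which are zero at $y$ inject into
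\[
\H^1(Y_{\ol F},T_\ell B)^{G_F}=\Hom_{G_F}(T_\ell\Alb Y,T_\ell B)=\Hom(\Alb Y,B)\otimes\Z_\ell.
\]
So they all come from $\A(Y)\otimes\Z_\ell$, and $\xi=0$.
\end{proof}

\begin{lemma}\label{lem:Sha}
Let $U/k$ be a smooth integral variety with function field $K$, and let $\A/U$ be an Abelian scheme with generic fibre $A$. Then $\Sha(A/K)[\ell^\infty]\subseteq\H^1(U,\A)[\ell^\infty]\subseteq\H^1(K,A)$. A subgroup of $\H^1(U,\A)[\ell^\infty]$ is finite iff its Tate module is zero. If $U$ is proper, the first inclusion is an equality.
\end{lemma}
\begin{proof}
The second inclusion follows from the N\'eron mapping property~\cite[Theorem~3.3]{Kel16}. Lift an element of $\Sha(A/K)[\ell^n]$ to $\H^1(K,A[\ell^n])$. At a point $v\in U$ of codimension $1$, the group $A(K_v^{sh})$ is $\ell$-divisible, so the lift is unramified at $v$. By purity of the branch locus it comes from $\H^1(U,\A[\ell^n])$. This gives the first inclusion.

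Since $\H^1(U,\A[\ell])$ is finite, $\H^1(U,\A)[\ell^\infty]$ is cofinitely generated, which gives the finiteness criterion. If $U$ is proper, every valuation has a centre on $U$, and smooth torsors over strictly Henselian rings are trivial.
\end{proof}

\section{Torsors which are trivial along a nef and big divisor}\label{sec:big}

In the first three subsections, $S$ is a normal integral projective surface over a finitely generated field $F$, with function field $K$. We fix a nef effective Cartier divisor $D$ with $D^2>0$, an open subscheme $U\supseteq D$, and an Abelian scheme $\A\subseteq\PP^n_U$ with generic fibre $A$.

\subsection{Heights and congruences}

A \textbf{model} is a smooth projective surface $Y/\ol F$ dominating $S$ whose function field is a finite extension of $K\ol F$ inside $\ol K$. Let $D_Y$ be the pull-back of $D$. Every $z\in\PP^n(\ol K)$ is a morphism on some model, and we put
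\[
h(z)=(z^*\Oc(1)\cdot D_Y)/D_Y^2.
\]
This is the Weil height for the prime divisors $\Gamma$ of $S$ with the weights $(\Gamma\cdot D)/D^2\geq0$. It is invariant under $\operatorname{Aut}(\ol K/K)$. A subset of $A(\ol K)$ has bounded height iff it has bounded N\'eron-Tate height for a symmetric ample class. The latter is a positive semi-definite quadratic form, so it vanishes on torsion points~\cite[Chapters~4 and~5]{Lang}.

Let $\mathcal V$ be the set of real valuations $w$ of $\ol K$ lying over a component of $D$, normalised by $w(D)=1$. Let $a\colon\mathcal V\to\R$ be a function which depends only on the restriction of $w$ to some model $Y$. All functions on $\mathcal V$ below are of this kind. Its \textbf{mean} is
\[
\av a=\frac1{D_Y^2}\sum_Ea(E)\mult_E(D_Y)\,(E\cdot D_Y),
\]
where $E$ runs through the components of $D_Y$ which are not contracted in $S$. By the projection formula, the mean is independent of $Y$. It is invariant under $\operatorname{Aut}(\ol K/K)$, and $\av1=1$. Since $D_Y$ is nef, every effective divisor $B$ on $Y$ satisfies
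\begin{equation}\label{eq:mean}
\av{w(B)}\leq(B\cdot D_Y)/D_Y^2.
\end{equation}
We say that a relation holds \textbf{to order $a$} if, for every $w\in\mathcal V$, it holds over the valuation ring of $w$ modulo the ideal $\{x:w(x)\geq a(w)\}$.

\begin{lemma}[Liouville inequality]\label{lem:Liou}
Let $V\subseteq\PP^n_U$ be a closed subscheme. There is a constant $c_V$ with the following property. If $z\in\PP^n(\ol K)$ lies in $V$ to order $a$ and $\av a>c_V(h(z)+1)$, then $z\in V(\ol K)$.
\end{lemma}
\begin{proof}
The closure of $V$ in $\PP^n\times S$ is cut out by sections of $\Oc(e)\boxtimes\mathscr L$ for some $e$ and some ample $\mathscr L$. If $z\notin V(\ol K)$, one of them pulls back to a non-zero section of $z^*\Oc(e)\otimes\mathscr L$ on a model. It vanishes to order $a$, so~\eqref{eq:mean} gives $\av a\leq e\,h(z)+(\mathscr L\cdot D)/D^2$.
\end{proof}

\subsection{Approximation of morphisms on a thickened curve}

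The constants in the next proposition do not depend on the model. This is essential, since we will apply it to coverings of unbounded degree.

\begin{proposition}\label{prop:approx}
Let $c>0$, and let $m>4c$ be an integer. Let $Y$ be a model and $\varphi\colon mD_Y\to\PP^n_{\ol F}$ a morphism with $\deg(\varphi^*\Oc(1)|_{D_Y})\leq cD_Y^2$. Then there are $z\in\PP^n(\ol K)$ and $a\colon\mathcal V\to[0,m]$ such that $z=\varphi$ to order $a$ and
\[
h(z)\leq2nc,\qquad\av a\geq m-2nc.
\]
\end{proposition}
\begin{proof}
Write $D$ for $D_Y$, and assume first that $n=1$. The kernel $\mathscr E$ of $(\varphi_0,\varphi_1)\colon\Oc_Y^2\to\varphi^*\Oc(1)$ is locally free of rank $2$, with
\[
c_1(\mathscr E)=-mD,\qquad c_2(\mathscr E)=\deg\varphi^*\Oc(1)\leq mcD^2.
\]
Hence $4c_2-c_1^2<0$. Bogomolov's inequality in characteristic $p$~\cite[Theorem~3.2]{Langer} says that $4c_2-c_1^2\geq0$ if all Frobenius pull-backs are slope semistable for an ample divisor $H$. So for some $Q=p^e$, the bundle $\mathrm{Fr}^{e*}\mathscr E$ has a saturated invertible subsheaf $\Oc(-E)$ with $(QmD-2E)\cdot H>0$. Computing $c_2$ from this subsheaf gives
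\begin{equation}\label{eq:c2}
E\cdot(QmD-E)\leq Q^2mcD^2.
\end{equation}
It follows that $(QmD-2E)^2>0$, and so $(QmD-2E)\cdot D>0$ by the Hodge index theorem.

The Frobenius of $Y$ is flat. So the inclusion of $\Oc(-E)$ is given by sections $u_0,u_1$ of $\Oc(E)$, not both zero, with
\begin{equation}\label{eq:rel}
u_0\varphi_0^Q+u_1\varphi_1^Q=0\quad\text{on }QmD.
\end{equation}
Put $x=(E\cdot D)/(QD^2)$. Then $0\leq x<m/2$, and $E^2\leq Q^2x^2D^2$ by the Hodge index theorem. Now~\eqref{eq:c2} gives $x(m-x)\leq mc$, whence $x\leq2c$.

Let $B$ be the largest divisor on which $u_0$ and $u_1$ both vanish, and put $z=(u_1^{1/Q}:-u_0^{1/Q})$. Then
\[
0\leq h(z)=((E-B)\cdot D)/(QD^2)\leq x.
\]
By~\eqref{eq:rel}, $z=\varphi$ to order $a(w)=\max(0,m-w(B)/Q)$, and $\av a\geq m-x$ by~\eqref{eq:mean}. This settles the case $n=1$.

For general $n$, choose coordinates over $\ol F$ such that $\varphi_0$ is non-zero at the generic points of $D$ and has no common zero with any $\varphi_i$, $i\geq1$. The case $n=1$, applied to $(\varphi_0:\varphi_i)$, gives points $z_i\in\PP^1(\ol K)$ and functions $a_i$. Since $\av{a_i}>0$ and $\varphi_i/\varphi_0$ is integral at every $w$, we have $z_i\neq\infty$. Take $z=(1:z_1:\dots:z_n)$ and $a=\min_ia_i$. Then $h(z)\leq\sum_ih(z_i)$ and $m-a\leq\sum_i(m-a_i)$.
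\end{proof}

\subsection{A gap principle for torsors}

Let $\eta_i$ be the generic points of $D$. Fix a norm $\|\cdot\|$ on the finite dimensional vector space $M=\bigoplus_i\A(\kappa(\eta_i))\otimes\R$.

\begin{proposition}\label{prop:gap}
There is an integer $m\geq1$ with the following property. Let $P/U$ be an $\A$-torsor, with $N$ and $\psi$ as in~\eqref{eq:psi}. If there is a section $y\in P(mD)$ with $\|\psi(y)/N\|\leq1$, then $P(K)\neq\emptyset$.
\end{proposition}
\begin{proof}
In this proof, all bounds are independent of $m$, $P$, $N$, $\psi$ and $y$.

Choose $t\in P(\ol K)$ with $\psi(t)=0$, and a model $Y$ over which $t$ is rational. Since $\psi^{-1}(0)$ is finite over $U$, the point $t$ extends to a section over the preimage of $U$ in $Y$. Consider
\[
\varphi=y-t\colon mD_Y\to\A\to\PP^n.
\]
As a section of $\A$ it satisfies $N\varphi=\psi(y)$.

We first bound its degree. Let $H$ be ample on $S$ and let $E$ be a component of $D_Y$. If $E$ is contracted in $S$, then $\varphi(E)$ lies in a fibre of the finite morphism $[N]$, so $\varphi|_E$ is constant. If $E$ lies over $\eta_i$, then $\varphi|_E$ is an $N$-th division point of $\psi(y)(\eta_i)$. Since $\|\psi(y)/N\|\leq1$, its N\'eron-Tate height over the function field $\kappa(\eta_i)/F$ is bounded. Hence so is its Weil height, which is a fixed multiple of $\deg(\varphi^*\Oc(1)|_E)/(H\cdot E)$. Sum over $E$ and use $(H\cdot D_Y)/D_Y^2=(H\cdot D)/D^2$. This gives
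\[
\deg(\varphi^*\Oc(1)|_{D_Y})\leq cD_Y^2
\]
with a constant $c$.

For $m>4c$, let $z$ and $a$ be given by Proposition~\ref{prop:approx}. The point $z$ has bounded height and lies in $\A$ to order $a$. If $m$ is large, Lemma~\ref{lem:Liou} shows that $z\in A(\ol K)$. Put $x=z+t\in P(\ol K)$. Then $x=y$ to order $a$.

Let $\gamma\in\operatorname{Aut}(\ol K/K)$. Since $y$ is defined on $mD\subseteq S$, we have $\gamma x=y$ to order $a'(w)=a(w\circ\gamma)$. Hence $\gamma x-x\in A(\ol K)$ is zero to order $\min(a,a')$, and
\[
\av{\min(a,a')}\geq\av a+\av{a'}-m\geq m-4nc.
\]
On the other hand, $\gamma x-x=(\gamma z-z)+(\gamma t-t)$ has bounded height, because $\gamma t-t$ is a torsion point. If $m$ is large, Lemma~\ref{lem:Liou} for the zero section gives $\gamma x=x$.

So $P$ has a point over a purely inseparable extension of $K$. Its class in $\H^1(K,A)$ is then killed by a power of $p$. It is also killed by $N$, so it is zero.
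\end{proof}

\subsection{Conclusion}

\begin{theorem}\label{thm:surface}
Let $S$ be an integral projective surface over a finitely generated field, $D$ a nef effective Cartier divisor with $D^2>0$, and $\A$ an Abelian scheme over an open subscheme $U\supseteq D$. If $\xi\in\T(U)$ vanishes at the generic points of $D$, it vanishes at the generic point of $S$.
\end{theorem}
\begin{proof}
We may assume that $S$ is normal. Let $m$ be as in Proposition~\ref{prop:gap}, and let $G$ be the kernel of $\H^1(U,\A)[\ell^\infty]\to\H^1(mD,\A)$. All $\xi_n$ lie in $G$ by Lemma~\ref{lem:curve}. So it suffices to show that $G$ has finite image in $\H^1(K,A)$.

The image $\Lambda$ of $\A(mD)$ in $M$ is a lattice in its real span. Cover a bounded fundamental domain by finitely many sets of diameter at most $1$. For $[P]\in G$, choose $N$, $\psi$ and $y\in P(mD)$, and put $v(P)=\psi(y)/N\in\Lambda\otimes\Q$. Translating $y$ changes $v(P)$ by an arbitrary element of $\Lambda$, so we may take $v(P)$ in the fundamental domain.

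Suppose that $v(P)$ and $v(P')$ lie in the same set of the covering. Replacing $(N,\psi)$ by $(jN,j\psi)$ does not change $v(P)$, so we may assume $N=N'$. Then the difference torsor $P-P'$, with $\psi-\psi'$ and $y-y'$, satisfies the hypothesis of Proposition~\ref{prop:gap}. Hence $P$ and $P'$ have the same class in $\H^1(K,A)$.
\end{proof}

\begin{corollary}\label{cor:big}
Let $Y/k$ be an integral projective variety of dimension $n\geq2$, $\pi\colon Y\to\PP^r$ a morphism and $H=\pi^*\Oc(1)$. Let $D$ be a nef effective Cartier divisor with $D^2\cdot H^{n-2}>0$. Let $\A$ be an Abelian scheme over an open subscheme $U$ with $\dim\pi(D\setminus U)\leq n-3$. If $\xi\in\T(U)$ vanishes at all points of $D\cap U$, it vanishes at the generic point of $Y$.
\end{corollary}
\begin{proof}
Let $V$ be the affine space of $(n-2)$-tuples of linear forms on $\PP^r$. Let $I\subseteq Y\times V$ consist of the pairs $(y,v)$ for which the forms vanish at $\pi(y)$. This is a vector bundle over $Y$. The generic fibre $S$ of $I\to V$ is an integral projective surface over $k(V)$. The pull-back $D_S$ is nef with $D_S^2=D^2\cdot H^{n-2}$. It lies over $U$, because $n-2$ generic hyperplanes have no common point on $\pi(D\setminus U)$. Now apply Theorem~\ref{thm:surface} and Lemma~\ref{lem:basic}\,(b).
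\end{proof}

\section{Induction over the Newton strata}\label{sec:Newton}

\subsection{Abelian schemes with constant Newton polygon}

We need the following facts on \emph{completely slope divisible} $p$-divisible groups, due to Frans Oort and Thomas Zink~\cite[1.2, 1.5, 2.1 and 2.3]{OZ}.
\begin{enumerate}
\item[(OZ1)] Such a group has a filtration by $p$-divisible subgroups whose graded pieces $G_i$ satisfy $G_i\cong G_i^{(p^e)}$ for some $e>0$.
\item[(OZ2)] A $p$-divisible group over a field is completely slope divisible iff over the algebraic closure it is a direct sum of isoclinic groups defined over a finite field.
\item[(OZ3)] A $p$-divisible group with constant Newton polygon over a normal integral Noetherian scheme is isogenous to a completely slope divisible one.
\item[(OZ4)] A $p$-divisible group with constant Newton polygon over an integral scheme is completely slope divisible if its generic fibre is.
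\end{enumerate}

\begin{lemma}\label{lem:OZ}
Let $\A$ be an Abelian scheme of relative dimension $g$ with constant Newton polygon over a normal integral variety $W/k$. After replacing $W$ by a connected finite \'etale covering, there is a morphism $\mu\colon W\to\M_{8g}$ such that $\mu^*\omega$ is torsion and
\[
\iota(\A_w)=\dim\ol{\{\mu(w)\}}\quad\text{for all }w\in W.
\]
\end{lemma}
\begin{proof}
By (OZ1), an Abelian scheme with completely slope divisible $p$-divisible group has $\omega\cong\omega^{p^e}$, so its Hodge bundle is torsion. By (OZ3), $\A$ is isogenous to such an Abelian scheme $\A'$. By (OZ2) and (OZ4), $\B=(\A'\times\A'^t)^4$ is again of this kind. It is principally polarised and acquires a level structure over a finite \'etale covering. Let $\mu$ be its classifying morphism. Since $\A_w$ is an isogeny factor of $\B_w$, we have $\iota(\A_w)\leq\dim\ol{\{\mu(w)\}}$.

Conversely, suppose that $\A_w$, and hence $\B_w$, is geometrically isogenous to an Abelian variety defined over an algebraically closed field $F\subseteq\ol{\kappa(w)}$. Let $V$ be the closure in $\M_{8g}\otimes F$ of the point given by $\B_w$. At every valuation which is trivial on $F$, the Abelian variety $\B_w$ has potentially good reduction with unchanged Newton polygon. So $V$ is proper and has constant Newton polygon. By (OZ4), the ample bundle $\omega|_V$ is torsion. Hence $V$ is a point, and $\dim\ol{\{\mu(w)\}}\leq\operatorname{trdeg}F$.
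\end{proof}

\begin{remark}
If $W$ is proper, $\mu$ is constant. So $s=0$ in Theorem~\ref{main1} if the Newton polygon is constant.
\end{remark}

\subsection{The inductive step}

By a \emph{subvariety} $Z$ of $\M_g^*$ we mean an integral closed subscheme meeting $\M_g$. Write $\partial Z=Z\setminus\M_g$, and let $\iota(Z)$ be the isogeny dimension at the generic point. Let $J(Z)\subseteq Z\cap\M_g$ be the closed set where the Newton polygon differs from the generic one, and let $\ol J(Z)$ be its closure in $Z$. Schemes over $\M_g$ carry the pull-back $\A$ of the universal Abelian scheme.

\begin{proposition}\label{prop:step}
Let $Y/k$ be integral and projective, and let $\pi\colon Y\to\M_g^*$ have as image a subvariety $Z$ of dimension $n$. Assume that
\[
\iota(Z)\neq1,\qquad\dim\partial Z\leq n-2,\qquad\dim(\ol J(Z)\setminus\M_g)\leq n-3.
\]
If $\xi\in\T(\pi^{-1}\M_g)$ vanishes at all points above $J(Z)$, it vanishes at the generic point of $Y$.
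\end{proposition}
\begin{proof}
By Lemma~\ref{lem:basic}\,(b), we may replace $Y$ by alterations.

Suppose that $\iota(Z)=0$. Then the generic fibre has potentially good reduction everywhere, so $\partial Z=\emptyset$. After an alteration, $\A/Y$ is isogenous to an Abelian scheme which is constant over a finite field. By Lang's theorem $\xi$ vanishes at closed points, so Lemma~\ref{lem:const} applies.

Suppose that $\iota(Z)\geq2$. Lemma~\ref{lem:const} for the generic fibre of $Y\to Z$ allows us to replace $Y$ by the closure of a closed point of this fibre. So assume that $\pi$ is generically finite.

Apply Lemma~\ref{lem:OZ} to the normalisation of $(Z\cap\M_g)\setminus J(Z)$ to get $W$ and $\mu$. Embed $\M_{8g}^*$ into $\PP^r$ by a power of $\omega$ which is trivial on $W$. Then $\mu=(f_0:\dots:f_r)$ with regular functions $f_i$ on $W$, and the image of $(f_0,\dots,f_r)$ has dimension at least $\iota(Z)\geq2$. Since $\partial Z$ has codimension at least $2$, the $f_i$ extend to the normalisation of $Z\setminus\ol J(Z)$ in $k(W)$.

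After an alteration, $Y$ is normal, $k(Y)$ contains $k(W)$, and $f=(1:f_0:\dots:f_r)$ is a morphism $Y\to\PP^{r+1}$. Let $D$ be the pull-back of the hyperplane at infinity. It is a nef effective Cartier divisor lying above $\ol J(Z)$.

Let $H$ be the pull-back of a very ample class on $\M_g^*$. Since $\dim f(Y)\geq2$, the class $D^2$ is represented by the preimage of a general linear space of codimension $2$. This preimage meets the open set where $\pi$ is quasi-finite, so $D^2\cdot H^{n-2}>0$. Now apply Corollary~\ref{cor:big} with $U=\pi^{-1}\M_g$.
\end{proof}

\subsection{The two criteria}

\begin{proof}[Proof of Theorem~\ref{main1}]
By Lemma~\ref{lem:Sha}, it suffices to show that an element $\xi\in\T(X)$ which vanishes at $y_1,\dots,y_s$ vanishes everywhere. We may replace $\A$ by $(\A\times\A^t)^4$ and $X$ by a connected finite \'etale covering. So assume that $\A$ is given by a morphism $X\to\M_g$.

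We use induction over the finite partially ordered set of Newton polygons. By Lemma~\ref{lem:basic}\,(c), it suffices to treat the generic point $y$ of a component of a stratum, assuming that $\xi$ vanishes on all more special strata. If $\iota(\A_y)=1$, then $y$ is one of the $y_i$. Otherwise Proposition~\ref{prop:step} applies to the closure of $y$, whose image has empty boundary.

The last assertion of the theorem follows from~\cite[Theorem~1]{Kel19}.
\end{proof}

The second criterion involves only the image in the moduli space. We use the purity theorem of Johan de Jong and Frans Oort~\cite[Theorem~4.1]{dJO}: on an integral variety, the locus where the Newton polygon of an Abelian scheme is not the generic one is empty or of pure codimension $1$.

\begin{definition}
The \textbf{Newton components} of a subvariety $Z\subseteq\M_g^*$ are $Z$ itself and, recursively, the Newton components of the irreducible components of $\ol J(Z)$. We call $Z$ \textbf{admissible} if every Newton component $Z'$ satisfies $\iota(Z')\neq1$ and $\dim\partial Z'\leq\dim Z'-2$.
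\end{definition}

\begin{theorem}\label{thm:adm}
Let $A$ be a principally polarised Abelian variety over a finitely generated field $K$. If the closure $Z\subseteq\M_g^*$ of a moduli point of $A$ is admissible, then $\Sha(A/K)[\ell^\infty]$ is finite.
\end{theorem}
\begin{proof}
We claim the following. If $Y$ is integral and projective and $\pi\colon Y\to\M_g^*$ has admissible image $Z$, then every $\xi\in\T(\pi^{-1}\M_g)$ vanishes at the generic point of $Y$.

We use induction on $\dim Z$. By Proposition~\ref{prop:step}, it suffices to show that $\xi$ vanishes above $J(Z)$. Let $Y\to Z_1\to Z$ be the Stein factorisation, and let $J_1\subseteq Z_1$ be the preimage of $J(Z)$. By purity on $Z_1$, the generic points of $J_1$ map to generic points of $J(Z)$. So $\xi$ vanishes at every point of $Y$ above a generic point of $J_1$, by the induction hypothesis for the closure of this point. Since $Y\to Z_1$ is proper and surjective, every fibre over $J_1$ contains a specialisation of such a point. These fibres are proper and connected, and $\A$ is constant on each of them. By Lemmata~\ref{lem:basic}\,(c) and~\ref{lem:const}, $\xi$ vanishes on all of them. This proves the claim.

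Now choose a smooth projective variety $Y$ such that $k(Y)$ is a finite extension of $K$ and the moduli point extends to a morphism $\pi\colon Y\to\M_g^*$. By the claim and Lemma~\ref{lem:Sha} for $\pi^{-1}\M_g$, we have $T_\ell\Sha(A/k(Y))=0$. So $T_\ell\Sha(A/K)=0$ by Lemma~\ref{lem:basic}\,(b). We conclude by Lemma~\ref{lem:Sha}, applied to a smooth open model of $K$ over which $A$ has good reduction.
\end{proof}

\section{Proof of the conjecture for Abelian varieties with many moduli}\label{sec:moduli}

\subsection{Dimensions of strata and leaves}

We use two theorems of Oort. Draw $\nu$ as a lower convex polygon from $(0,0)$ to $(2g,g)$, and let $\lambda_1\geq\dots\geq\lambda_{2g}$ be its slopes.
\begin{enumerate}
\item[(O1)] By~\cite{O01}, $W_\nu$ has pure dimension
\[
d(\nu)=\#\{(x,y)\in\Z^2: 0\leq y<x\leq g,\ (x,y)\text{ lies on or above }\nu\}.
\]
\item[(O2)] By~\cite{O04,O09}, the central leaves in $W_\nu$ have dimension
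\[
e(\nu)=\sum_{i=1}^g(g+1-i)(2\lambda_i-1),
\]
and the isogeny leaves have dimension $d(\nu)-e(\nu)$.
\end{enumerate}
By (O1), $d(\nu)$ drops strictly under specialisation of $\nu$. It equals $\lfloor g^2/4\rfloor$ for the supersingular polygon, and it is at most $g(g-1)/2+f$ for $p$-rank $f$.

\begin{lemma}\label{lem:dims}
Let $Z\subseteq\M_g^*$ be a subvariety with generic Newton polygon $\nu$, and put $c=d(\nu)-\dim Z$.

\noindent(a) We have $\dim\partial Z\leq\dim Z+c-g$.

\noindent(b) If $\nu$ is supersingular, then $\iota(Z)=0$. Otherwise $\iota(Z)\geq\lfloor g/2\rfloor+1-c$.
\end{lemma}
\begin{proof}
(a) A point of $\partial Z$ lies in a copy of $\M_{g-r}$ with $r\geq1$. It corresponds to the Abelian part $B$ of a semi-Abelian degeneration over a complete discrete valuation ring whose generic fibre has polygon $\nu$~\cite[V.2]{FC}. Let $\nu_B$ be the polygon of $B$, and let $\nu'$ arise from it by adding $r$ slopes $0$ and $r$ slopes $1$. Grothendieck's specialisation theorem for the Abelian part of the Raynaud extension shows that $\nu'$ lies on or above $\nu$. By (O1), adding a pair of slopes $0,1$ in passing from dimension $j-1$ to dimension $j$ increases $d$ by $j$. Hence $d(\nu_B)\leq d(\nu')-g\leq d(\nu)-g$.

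(b) A supersingular Abelian variety is geometrically isogenous to a power of an elliptic curve defined over a finite field. So let $\nu$ be non-supersingular, and let $F$ be a field as in the definition of $\iota(Z)$. The generic point of $Z$ gives a point of $W_\nu\otimes F$ whose closure $V$ has dimension $\dim Z-\iota(Z)$.

The geometric generic fibre over $V$ is the target of an isogeny from an Abelian variety defined over $F$. The \'etale and multiplicative parts of the kernel are defined over $F$, so we may assume that the kernel is local-local. The pull-back of the polarisation is defined over $F$ as well. Thus $V$ lies in an isogeny leaf, and (O2) gives $\iota(Z)\geq e(\nu)-c$.

Finally, $\sum_{i\leq g}(2\lambda_i-1)$ is a positive integer, since the break points of $\nu$ are integral. Chebyshev's sum inequality gives $e(\nu)\geq(g+1)/2$, hence $e(\nu)\geq\lfloor g/2\rfloor+1$.
\end{proof}

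\subsection{Subvarieties of small codimension and complete intersections}

Admissibility can be checked over $\ol k$. Fix a projective embedding of $\M_g^*$. A \emph{general} hypersurface is a member of a suitable dense open set of hypersurfaces over $\ol k$ of any given degree. In Theorem~\ref{main2}\,(b), the hypersurfaces are chosen successively.

\begin{lemma}\label{lem:Bertini}
Let $Z$ be admissible, and assume that all its Newton components with $\iota>0$ have dimension at least $n\geq3$. For a general hypersurface $H$, every component of $Z\cap H$ is admissible, and its Newton components with $\iota>0$ have dimension at least $n-1$.
\end{lemma}
\begin{proof}
Choose $H$ meeting all Newton components $Z'$ of $Z$ and all $\partial Z'$ properly. A component $V$ of $Z'\cap H$ then has the same generic polygon as $Z'$, and $\dim\partial V\leq\dim V-2$. By purity, the components of $\ol J(V)$ are components of $\ol J(Z')\cap H$. So all Newton components to be considered are among these $V$.

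Take $W$ and $\mu$ for $Z'$ as in the proof of Proposition~\ref{prop:step}. By Lemma~\ref{lem:OZ}, $\iota(Z')=0$ implies $\iota(V)=0$. Let $\iota(Z')\geq2$, so that $\dim W\geq3$. The preimage $W_H$ of a general $H$ in $W$ is irreducible by Bertini's theorem, and $\iota(V)=\dim\mu(W_H)$. If $\mu$ is generically finite, this dimension is $\dim W-1\geq2$. Otherwise a general $H$ cuts a fixed general fibre of $\mu$ in a non-empty divisor, so $\dim\mu(W_H)=\dim\mu(W)\geq2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main2}]
By Theorem~\ref{thm:adm}, Lemma~\ref{lem:Sha}, \cite[Theorem~A]{EKQ} and~\cite[Theorem~1]{Kel19}, it suffices to show that $Z$ is admissible.

(a) In passing from a subvariety $Z'$ to a component of $\ol J(Z')$, the dimension drops by exactly $1$ by purity, while $d(\nu)$ drops by at least $1$. So every Newton component of $Z$ has codimension $c\leq\lfloor g/2\rfloor-1$ in its own Newton stratum. By Lemma~\ref{lem:dims}, it has $\iota=0$ or $\iota\geq2$, and its boundary has codimension at least $g-c\geq2$.

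(b) By the proof of (a), every component of $\ol W_\nu$ is admissible, and its Newton components have codimension $0$ in their strata. Those with $\iota>0$ are not supersingular, so they have dimension at least $\lfloor g^2/4\rfloor+1$. Hence Lemma~\ref{lem:Bertini} can be applied $\lfloor g^2/4\rfloor-1$ times.
\end{proof}

\begin{remark}\label{rem:sharp}
Let $E$ be a non-isotrivial elliptic curve over a global function field $F$. Let $B$ be the generic principally polarised Abelian variety of dimension $g-1$, over the function field $K$ of a component of $\M_{g-1}\otimes F$. Then $E\times B$ is ordinary, and its moduli fill a subvariety of codimension $g-1$ in $\M_g$. By Lemma~\ref{lem:basic}\,(b), $T_\ell\Sha(E/F)$ injects into $T_\ell\Sha(E\times B/K)$. So Theorem~\ref{main2}\,(a) in codimension $g-1$ would imply the conjecture of Birch and Swinnerton-Dyer for $E/F$.
\end{remark}

\section{Restriction to a curve}\label{sec:curve}

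\subsection{Comparison of the ranks}

\begin{proof}[Proof of Theorem~\ref{main3}\,(a)]
Let $d=\dim X\geq2$ and $C=D_1\cap\dots\cap D_{d-1}$. Since the $D_i$ are ample, $D_1\cap\dots\cap D_j$ has pure dimension $d-j$. Apply Corollary~\ref{cor:big} to its components and the divisor $D_{j+1}$, for $j=d-2,\dots,0$. Together with Lemmata~\ref{lem:basic}\,(c) and~\ref{lem:Sha}, this shows that $\T(X)\to\T(\tilde C)$ is injective.

Put $V=V_\ell\A$. The variety $\ol X\setminus\ol C$ is a union of $d-1$ affine open sets, so it has no cohomology in degrees above $2d-2$. By Poincar\'e duality, $\H^1_c(\ol X\setminus\ol C,V)=0$. Hence $\H^1(\ol X,V)$ injects into $\H^1(\ol C,V)$. The kernel of $\H^1(\ol C,V)\to\H^1(\tilde C_{\ol k},V)$ is a quotient of a sum of stalks of $V$, so it has weight $-1$. Therefore restriction is an injection $E_X\to E_{\tilde C}$ between the generalised Frobenius eigenspaces for the eigenvalue $1$. Their dimensions are $\rho(\A/X)$ and $\rho(\A/\tilde C)$.

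Suppose that $x\in E_X$ maps into $\A(\tilde C)\otimes\Q_\ell$. Then $x$ is Frobenius invariant, so $x\in\H^1(\ol X,V)^{G_k}=\H^1(X,V)$. By~\eqref{eq:Kummer} and the first paragraph, $x\in\A(X)\otimes\Q_\ell$. So $E_X/(\A(X)\otimes\Q_\ell)$ injects into $E_{\tilde C}/(\A(\tilde C)\otimes\Q_\ell)$.
\end{proof}

\subsection{A surface without rank preserving curves}

\begin{proof}[Proof of Theorem~\ref{main3}\,(b)]
Let $E/\F_4$ be the supersingular elliptic curve $y^2+y=x^3$. Its automorphism group contains the quaternion group $G$ of order $8$, which spans the quaternion algebra $\operatorname{End}(E)\otimes\Q$. By the construction of Godeaux and Serre~\cite{Ser}, $G$ acts freely on a smooth complete intersection surface $Y$ over some finite field $k\supseteq\F_4$. After enlarging $k$, choose a smooth hyperplane section $S$ of the threefold $(E\times Y)/G$. Let $S'\subset E\times Y$ be its preimage, and let $\A=(E\times S')/G$.

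By the weak Lefschetz theorem, $\Alb S'\to E$ is an isogeny. Hence
\[
\A(S)\otimes\Q=(\Hom(\Alb S',E)\otimes\Q)^G=(\operatorname{End}(E)\otimes\Q)^G=\Q,
\]
where $G$ acts by conjugation. So $\rk\A(S)=1$.

Let $C\to S$ be a smooth projective curve. The Newton polygon of $\A/C$ is constant, so $\rk\A(C)=\rho(\A/C)$ by Theorem~\ref{main1}. Since $\A/C$ has good reduction everywhere, all its local root numbers are $1$. So the sign in the functional equation is $+1$, and $\rk\A(C)$ is even.
\end{proof}

\end{document}
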